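\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\cc}{\mathbf c}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\Be}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title{Conformally embedded random triangulations converge to supercritical Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every matter central charge $\cc<25$, we prove that a family of random triangulations converges to Liouville quantum gravity (LQG) under discrete conformal embeddings. This covers the whole supercritical range $\cc\in(1,25)$. The triangulations are a bounded-degree version of the square subdivision model of Gwynne, Holden, Pfeffer and Remy. For $\cc>1$ they are infinite, and their ends lie at thick points of the Gaussian free field. We show that their Riemann uniformization is unique, that its conformal factor converges to the LQG field, that the Tutte embedding has the same limit, and that random walk reflected off of infinity converges to Brownian motion.

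The main step is a theorem about the free field: every compact set of thick points is removable for functions of finite Dirichlet energy, although such sets can have dimension arbitrarily close to $2$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and main results}

Let $\cc<25$ and define $Q>0$ by $\cc=25-6Q^2$. An {\bf LQG surface with matter central charge $\cc$} is a domain equipped with a variant $h$ of the Gaussian free field (GFF), considered modulo the conformal changes of coordinates
\begin{equation}\label{eq:coord}
h\mapsto h\circ f+Q\log|f'|.
\end{equation}
For $\cc<1$ one has $Q=2/\gamma+\gamma/2$ with $\gamma\in(0,2)$. In this range Gwynne, Miller and Sheffield \cite{GMS21} proved that mated-CRT maps converge to LQG under the Tutte embedding. Similar theorems are now known for several other maps and embeddings.

In Polyakov's string theory \cite{Pol81}, however, $\cc$ is the dimension of the space in which the surface lives. Dimensions $2,\dots,24$ all fall in the {\bf supercritical} range $\cc\in(1,25)$, where $Q<2$. The discrete surfaces proposed for this range \cite{GHPR20,AG23} are infinite and have infinitely many ends. Three new difficulties arise.
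\begin{enumerate}
\item A planar surface with many ends may have many inequivalent conformal embeddings.
\item Harmonic functions and random walk need a boundary condition at the ends. Gwynne and Sung \cite{GS25} constructed the walk which reflects there, and conjectured that it converges to Brownian motion on supercritical maps. This requires that the ends do not obstruct the walk.
\item The counting measure is infinite, so the limit has to be read from another observable.
\end{enumerate}
We resolve all three, for every $\cc<25$, for the model below. To our knowledge, this is the first proof that a conformally embedded random planar map converges to supercritical LQG.

\subsubsection{The triangulation}

Let $h$ be a whole-plane GFF and write $h_r(z)$ for its average on $\partial B_r(z)$. It is convenient to fix the additive constant by $h_{100}(0)=0$. Let $U=[0,1]^2$. Squares are closed, and a square $S$ has side length $|S|$ and center $v_S$. Following \cite{GHPR20}, its quantum size is
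\[
M(S)=e^{h_{|S|/2}(v_S)}|S|^Q .
\]
Fix $\ep\in(0,1)$. A dyadic square $S\subset U$ is \emph{heavy} if
\begin{itemize}
\item $M(S)>\ep$, and either $S=U$ or the parent of $S$ is heavy;
\item $S$ is not a square of side at most $\ep$ which meets $\partial U$.
\end{itemize}
The second condition, the \emph{boundary clause}, only serves to keep the boundary finite.

The model of \cite{GHPR20} subdivides the heavy squares. To keep degrees bounded, we say that a dyadic square in $U$ is \emph{split} if it intersects a heavy square of the same size. The maximal dyadic squares which are not split are the \emph{tiles}. They cover $U\setminus E^\ep$, where $E^\ep$ is the compact set of points which lie in heavy squares of every size. Join the center of each tile to all corners of tiles on its boundary. Together with the sides of the tiles, this gives a triangulation $\T^\ep$ of $U\setminus E^\ep$. We mark the vertex $o=v_U$ and the boundary vertex $0$.

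For $\cc>1$, the set $E^\ep$ is non-empty with probability tending to $1$ as $\ep\to0$ (see \cite{GHPR20}). Its points have thickness at least $Q$. The set of $Q$-thick points has dimension $2-Q^2/2=(\cc-1)/12$ \cite{HMP10}, which increases to $2$ as $\cc\to25$.

\subsubsection{The embeddings and the walk}

The following objects depend only on $\T^\ep$ as a marked planar map.

Make each face a unit equilateral triangle. A {\bf uniformization} is an injective conformal map $F^\ep$ from the resulting surface into $\overline\D$ which takes the boundary onto $\partial\D$, with $F^\ep(o)=0$ and $F^\ep(0)=1$. In this coordinate the metric of the surface is $e^{2\sigma^\ep(w)}|dw|^2$. We call $\sigma^\ep$ the {\bf conformal factor}.

A function on a finite non-empty set of vertices has a unique extension $u$ which minimizes $\sum_{x\sim y}|u(x)-u(y)|^2$. We call it the \emph{minimizing extension}. For a boundary vertex $y$, let $\mathfrak p(y)$ be the value at $o$ of the minimizing extension of the indicator of the counterclockwise boundary arc from $0$ to $y$. As in \cite{GS25}, the {\bf Tutte embedding} $\Phi^\ep$ is the minimizing extension of $y\mapsto e^{2\pi i\mathfrak p(y)}$.

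Let $A_n$ be the finite set of vertices on tiles of side at least $2^{-n}$. The energy of the minimizing extension from $A_n$ defines an electrical network on $A_n$. The walk on this network records the visits to $A_n$ of the {\bf random walk reflected off of infinity} \cite{GS25}. For large $n$, let $P^{\ep,n}_x$ be its conditional law given $\T^\ep$ when it is started at $x$, stopped at the boundary, mapped by $\Phi^\ep$ and linearly interpolated. Let $P_w$ be the law of Brownian motion from $w$ stopped at $\partial\D$. Let $d$ be the Prokhorov distance for curves modulo time parameterization.

Finally, let $\varphi:U\to\overline\D$ be the conformal map with $\varphi(o)=0$ and $\varphi(0)=1$.

\begin{thm}\label{thm:main}
Fix $\cc<25$. For each $\ep$, almost surely $\T^\ep$ is connected and has exactly one uniformization, whose image has full Lebesgue measure in $\D$. As $\ep\to0$, the following hold in probability.
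\begin{enumerate}
\item The field $Q\sigma^\ep$ converges, modulo additive constant, to the LQG field in the disk coordinate. That is, for each $f\in C_c^\infty(\D)$ with $\int f=0$,
\[
\int_\D Q\sigma^\ep f\ \longrightarrow\ \big(h\circ\varphi^{-1}+Q\log|(\varphi^{-1})'|,\ f\big).
\]
\item Both embeddings converge to $\varphi$, uniformly over all vertices:
\[
\sup_x|F^\ep(x)-\varphi(x)|+\sup_x|\Phi^\ep(x)-\varphi(x)|\to0 .
\]
\item The reflected walk converges to Brownian motion in the quenched sense:
\[
\limsup_{n\to\infty}\ \max_{x\in A_n}d\big(P^{\ep,n}_x,P_{\varphi(x)}\big)\to0 .
\]
\end{enumerate}
\end{thm}

\begin{remark}
The conjecture in \cite{GS25} is stated for the loop-decorated maps of \cite{AG23}, which are defined without a GFF. We prove its analog for the subdivision model. We do not prove it for those maps.
\end{remark}

\subsection{From ends to removability}

Interpolate a function on $\T^\ep$ linearly on each triangle. Its discrete energy is then comparable to its Dirichlet integral over $U\setminus E^\ep$. The central question is whether such a function can vary across $E^\ep$ at no cost, as the Cantor staircase does in one dimension.

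A compact set $E$ is \emph{removable} if it has zero area and $H^1(V\setminus E)=H^1(V)$ for every open $V$. Here $H^1=W^{1,2}$, and no continuity across $E$ is assumed. Such sets go back to Ahlfors and Beurling \cite{AB50}. They are totally disconnected, and every conformal embedding of the complement of one is a M\"obius map.

\begin{thm}\label{thm:rem}
Almost surely, every compact subset of
\[
\Big\{z\in\mathbb C:\ \liminf_{r\to0}\frac{|h_r(z)|}{\log(1/r)}>0\Big\}
\]
is removable.
\end{thm}

For $\cc<13$, the set $E^\ep$ has dimension less than $1$, so almost every line avoids it and removability is immediate. For $\cc>13$, lines do meet the $Q$-thick points, and one has to construct detours with very small total cost.

The medium with conductivity $e^{\beta h}$ is self-dual in law for every $\beta$, so its resistance across $n$ scales is $e^{o(n)}$. We show that the same holds for the conductivity $e^{-Ah^2/n}$, although it is not self-dual. The reason is that its logarithm is nearly linear in $h$ over a short block of scales. This conductivity is at most $1$, and for large $A$ it is negligible near thick points. It therefore supplies the detours.

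In Section~\ref{sec:main} we prove Theorem~\ref{thm:main} assuming Theorem~\ref{thm:rem}, which is proved in Section~\ref{sec:rem}. Section~\ref{sec:ext} lists open problems, and Appendix~\ref{sec:app} proves a zero-one law.

\subsection{Related works}

For $\cc<1$, the result of \cite{GMS21} rests on the invariance principle of \cite{GMS22}, which assumes that the cells are locally finite in the plane. This fails here. Later results include the Smith embedding of mated-CRT maps \cite{BGS25}, the Tutte embedding of tree-weighted maps \cite{Hol26}, their circle packing and uniformization \cite{HY26}, and random walk on FK--Ising maps \cite{OAI26}.

For $\cc\in(1,25)$, the subdivision model is due to \cite{GHPR20}. A variant of it is related to Laplacian determinants in \cite{APPS22}, and the continuum metric is constructed in \cite{DG23}. Aru, Papon and Powell \cite{APP23} proved that the thick points are totally disconnected, which does not by itself imply removability.

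Several of our tools come from elsewhere. The use of duality and Gaussian concentration for the conductivity $e^{\beta h}$ is from Biskup, Ding and Goswami \cite{BDG20}. Passing from squares to long rectangles by a conformal map is an idea of Dub\'edat and Falconet \cite{DF20}. Random Beltrami equations are homogenized in \cite{ARST20,IM19}, and Lemma~\ref{lem:rate} uses iterated singular integrals as in \cite{ARST20}. Section~\ref{sec:harm} adapts the variational method of \cite{DM86}.

\section{Preliminaries}

\subsection{Basic notation}

A dyadic square has \emph{level} $k$ if its side is $2^{-k}$. We write $R_k(z)$ for the level-$k$ square containing $z$, and $aS$ for the dilation of $S$ by the factor $a$ about its center. We write $a\preceq b$ if $a\le Cb$. Constants $c,C>0$ may depend on $Q$ but never on $\ep$.

The distance between two curves modulo time parameterization is the infimum of their uniform distance over increasing reparameterizations.

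\subsection{The Gaussian free field}\label{sec:gff}

We use the following standard facts (see \cite{BP,HMP10}).

In $B_{100}(0)$ the covariance of $h$ is $\log(100/|z-w|)$. So the law of $h$ is invariant under Euclidean motions within this ball, and under $h\mapsto-h$. If $B_r(z)\subset B_{100}(0)$, then $(h-h_r(z))|_{B_r(z)}$ is independent of $h_r(z)$, and after rescaling its law does not depend on $r$ or $z$.

Given the field outside a ball, the field inside is a zero-boundary GFF plus a harmonic function. The germ $\sigma$-algebra at a fixed point is trivial. The joint law of the restrictions to two disjoint closed squares is absolutely continuous with respect to the product law. A conformal image of $h$ is locally equivalent in law to $h$.

Gaussian concentration says that if $|Z(h+g)-Z(h)|\le L\|\nabla g\|_2$ for all $g$, then $\PP[|Z-\E Z|>t]\le2e^{-ct^2/L^2}$. We apply it using the bound
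\begin{equation}\label{eq:CM}
|g_{2^{-m}|B|}(z)-g_{|B|}(v_B)|\preceq\sqrt{m+1}\,\|\nabla g\|_{L^2(6B)},\qquad z\in3B,
\end{equation}
valid for every square $B$ and $m\ge0$.

\subsection{Quasiconformal maps}\label{sec:qc}

See \cite{AIM09} for the facts below. Let $\Be$ be the Beurling transform, with kernel $-1/(\pi z^2)$. It is an isometry of $L^2$, and its $L^p$ norm tends to $1$ as $p\to2$. Put $\kappa_0=2-\sqrt3<1/2$ and fix $p>2$ with $2\kappa_0\|\Be\|_p<1$.

Let $\mu$ be compactly supported with $|\mu|\le\kappa_0$. The \emph{principal solution} of $\bar\partial\Psi=\mu\,\partial\Psi$ is the homeomorphism $\Psi=\id+\mathcal C\omega$. Here $\mathcal C$ is the Cauchy transform and $\omega=\mu(1+\Be\omega)$. If $\mu$ is supported in a fixed square, then $\|\omega\|_p$, a H\"older norm of $\Psi-\id$, and the $L^{p/2}$ norm of the Jacobian on the square are bounded by constants. Every $H^1_{\rm loc}$ solution on an open set is a holomorphic function of $\Psi$ (Sto\"ilow factorization).

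\subsection{A zero-one law}

Call a dyadic square $R$ \emph{interior} if $5R$ lies in the interior of $U$.

\begin{defn}
Random vectors $Y^\ep(R)$, indexed by interior squares, are \emph{local} if there are measurable functions $y^\ep_k$ such that for each interior $R$ of level $k$,
\[
Y^\ep(R)-y_k^\ep\big(h(v_R+\cdot)|_{5R-v_R}\big)\to0\quad\text{in probability as }\ep\to0 .
\]
\end{defn}

\begin{lem}\label{lem:01}
Suppose $Y^\ep$ is local and $(h,Y^\ep)\to(h,Y)$ in law along a sequence $\ep\to0$. Suppose that almost surely $\lim_k4^kY(R_k(z))$ exists for a.e.\ $z\in U$. Then this limit is almost surely equal a.e.\ to a deterministic constant.
\end{lem}

The proof is in Appendix~\ref{sec:app}. The constant may depend on the sequence, which will not matter.

\section{Proofs of main results}\label{sec:main}

\subsection{Geometry of the triangulation}\label{sec:geom}

The parent of a split square is split. Let $S$ be a tile of side $s$. Its parent meets a heavy square $H$ of side $2s$. A dyadic square of side $4s$ which meets $S$ is within $\ell^\infty$ distance $2s$ of $H$. It therefore meets the parent of $H$, so it is split. Hence the sides of two touching tiles differ by a factor of at most $2$, and all faces of $\T^\ep$ are right isosceles triangles.

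The triangulation is locally finite in $U\setminus E^\ep$, and $E^\ep$ is disjoint from $\partial U$. For each $m$, almost surely all squares of level at most $m$ are heavy when $\ep$ is small. So the \emph{mesh}, the largest diameter of a tile, tends to $0$.

By the continuity estimates for circle averages \cite{HMP10}, each $z\in E^\ep$ satisfies $\liminf_{r\to0}h_r(z)/\log(1/r)\ge Q$. Thus $E^\ep$ is removable by Theorem~\ref{thm:rem}. In particular $U\setminus E^\ep$ is connected, and so is $\T^\ep$.

Let $\T^{\ep,m}$ be the triangulation obtained by applying our rule to all dyadic squares of the plane, without the boundary clause, after declaring every square of level at most $m$ to be heavy. Its face at $z$ is determined by $h|_{B_{3\cdot2^{-m}}(z)}$. The rule commutes with the translations and quarter turns that preserve $2^{-m}\mathbb Z^2$. For fixed $m$, the triangulations $\T^{\ep,m}$ and $\T^\ep$ agree on any compact subset of the interior of $U$ with probability tending to $1$. This is the source of all locality statements below.

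The \emph{Beltrami coefficient} of one of these triangulations is defined on each face as that of an orientation-preserving affine map onto an equilateral triangle. Its modulus is $\kappa_0$, and it changes sign under a quarter turn. We set it to be zero off the faces.

\subsection{The uniformization}

\begin{lem}\label{lem:unique}
Almost surely $\T^\ep$ has exactly one uniformization. Viewed as a function on $U\setminus E^\ep$, it extends to a $\sqrt3$-quasiconformal homeomorphism $U\to\overline\D$.
\end{lem}
\begin{proof}
Composing the principal solution for $\T^\ep$ with a Riemann map gives such a homeomorphism $F$. Let $F'$ be another uniformization. On $U\setminus E^\ep$ it solves the same Beltrami equation and is injective, so its Dirichlet integral is $\preceq\area(\D)$. By removability $F'\in H^1(U)$. Hence $F'=g\circ F$ with $g$ holomorphic in $\D$. The map $g$ is injective on a dense open set, so it is injective. It preserves $\partial\D$ and fixes $0$ and $1$, so $g=\id$.
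\end{proof}

Quasiconformal maps preserve null sets, so the image of the surface has full measure.

For the conformal factor we need a rate of convergence. Define
\[
X_k(z)=h_{8\cdot2^{-k}}(z)-Qk\log2-\log\ep .
\]
This measures how far the subdivision near $z$ is from stopping at level $k$.

\begin{lem}\label{lem:rate}
Let $z\in U$, $k\ge0$ and $m\ge1$, and let $P$ be $R_k(z)$ or $3R_k(z)$. There is a random variable $\delta$ with
\[
\E[\delta\mid X_k(z)]\le Ce^{-c\sqrt m}
\]
and the following property. Let $\mu$ be supported in $P$ with $|\mu|\le\kappa_0$. Suppose that $\mu$ equals the Beltrami coefficient of $\T^{\ep,k+m}$ at all points of $P$ farther than $3\cdot2^{-k-m}$ from $\partial P$. Then its principal solution satisfies $\sup|\Psi-\id|\le\delta2^{-k}$.
\end{lem}
\begin{proof}
Condition on $X_k(z)$, rescale so that $k=0$, and assume that $m$ is large. Let $\mu_0$ be the Beltrami coefficient of $\T^{\ep,m}$ multiplied by $\one_P$. Let $\psi_r$ be a smooth radial probability density supported in $B_r(0)$, and put $\Be_r\omega=\Be(\omega-\psi_r*\omega)$. By the mean value property, the kernel of $\Be_r$ is supported in $B_r(0)$.

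Set $L=2^{\lfloor\sqrt m\rfloor}$, $r_j=2^{-m}L^{j+1}$ and $N=\lfloor\sqrt m/2\rfloor-1$, so that $r_N\le2^{-m/2}$. Define
\[
\omega_0=0,\qquad\omega_{j+1}=\mu_0(1+\Be_{r_j}\omega_j).
\]
Since $2\kappa_0\|\Be\|_p<1$, we have $\|\omega_j\|_p\preceq1$. By induction, $\omega_j(w)$ depends only on the field within distance $s=2r_{j-1}$ of $w$. We claim that
\begin{equation}\label{eq:weak}
\E\|\psi_{r_j}*\omega_j\|_2^2\preceq L^{-1}+r_j^{1-2/p},\qquad1\le j\le N.
\end{equation}

Let $B$ be a dyadic square of side $s$ with $3B\subset P$, and let $Y_B$ be the average of $\omega_j$ over $B$. It is a function of $h|_{3B}$. Applying the $L^p$ bound with $\mu_0\one_{3B}$ in place of $\mu_0$ gives $|Y_B|\preceq1$. A quarter turn changes the sign of both $\mu_0$ and the kernel of $\Be_r$. So $Y_B$ changes sign when the field is turned by a quarter about $v_B$.

Let $B'$ be another such square with $t=|v_B-v_{B'}|\ge10s$. Condition on the field outside $B_{t/2}(v_B)$, and let $\mathfrak h$ be the harmonic part inside. If $\mathfrak h$ is replaced by the constant $\mathfrak h(v_B)$, the conditional law becomes rotation invariant and $Y_B$ has mean zero. By the Cameron--Martin theorem, this replacement changes the law of $h|_{3B}$ by $\preceq s\sup_{4B}|\nabla\mathfrak h|$ in total variation. This quantity has mean $\preceq s/t$. Hence $|\E Y_B\overline{Y_{B'}}|\preceq s/t$.

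Away from $\partial P$, the function $\psi_{r_j}*\omega_j$ is, up to an error $O(L^{-1})$, a weighted average of order $L^2$ of the variables $Y_B$. So its second moment is $\preceq L^{-1}$. The layer of width $O(r_j)$ around $\partial P$ contributes $\preceq r_j^{1-2/p}$ by H\"older's inequality. This proves \eqref{eq:weak}.

Now let $\omega=\mu(1+\Be\omega)$. Then
\[
\omega-\omega_{j+1}=\mu\Be(\omega-\omega_j)+\mu\Be(\psi_{r_j}*\omega_j)+(\mu-\mu_0)(1+\Be_{r_j}\omega_j).
\]
The last term has $L^2$ norm $\preceq2^{-cm}$. Iterating gives
\[
\|\psi_{r_N}*\omega\|_2\preceq\kappa_0^N+2^{-cm}+\sum_{j\le N}\|\psi_{r_j}*\omega_j\|_2 .
\]
The right side does not depend on $\mu$ and has mean $\preceq e^{-c\sqrt m}$. By interpolation, a positive power of it bounds the $L^{p'}$ norm of $\psi_{r_N}*\omega$ for $p'\in(2,p)$. That norm in turn bounds the supremum of $\psi_{r_N}*(\Psi-\id)=\mathcal C(\psi_{r_N}*\omega)$. By H\"older continuity, removing the convolution costs $O(r_N^c)$.
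\end{proof}

In the rest of this subsection and the next, we drop the boundary clause. This changes the triangulation only within distance $O(\ep)$ of $\partial U$. The symbols $F^\ep$ and $\sigma^\ep$ keep their original meaning. For a square $P\subset U$, let $\Psi^P$ be the principal solution for the Beltrami coefficient restricted to $P$, and put $\Psi=\Psi^U$.

Let $\ep\to0$ and then $m\to\infty$ in Lemma~\ref{lem:rate}. This shows that $\Psi\to\id$ and $\Psi^{3R}\to\id$ uniformly, in probability, for each interior $R$. Away from $\partial U$ we have $F^\ep=g^\ep\circ\Psi$ with $g^\ep$ conformal. The maps $F^\ep\circ\varphi^{-1}$ are uniformly quasiconformal self-maps of the disk fixing $0$ and $1$, so they form a precompact family. Every subsequential limit is conformal, hence is the identity. Therefore, in probability,
\begin{equation}\label{eq:F}
F^\ep\to\varphi\ \text{ uniformly},\qquad g^\ep\to\varphi\ \text{ locally uniformly with all derivatives}.
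\end{equation}

\subsection{Convergence of the conformal factor}

Let $J$ be the Jacobian of $\Psi$ and let $\tilde\sigma$ be the conformal factor in the coordinate $\Psi$. Write $\bar h(R)$ for the average of $h$ over a square $R$, and let $\hat h$ be the function equal to $\bar h(S)$ on each tile $S$. On a face $T$, comparing areas gives $e^{2\tilde\sigma\circ\Psi}J=\sqrt3/(4\area T)$. Thus
\begin{equation}\label{eq:sigma}
Q\tilde\sigma\circ\Psi+\log\ep=\hat h+G-\tfrac Q2\log J,\qquad G:=\log\ep+\tfrac Q2\log\frac{\sqrt3}{4\area T}-\hat h .
\end{equation}
We have to integrate this against $J$. The delicate term is $J\hat h$, since both factors oscillate on many scales. For a dyadic square $R$ with children $R'$, let
\[
b(R)=\sum_{R'}\frac{\area\Psi(R')}{\area\Psi(R)}\big(\bar h(R')-\bar h(R)\big),\qquad e(R)=\max_{R'}\Big|\frac{\area\Psi(R')}{\area\Psi(R)}-\frac14\Big| .
\]
Let $W(z)$ be the sum of $b(R)$ over all split squares $R$ containing $z$.

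\begin{lem}\label{lem:GW}
For each $q<\infty$, the expectation of $\one_{\{U\text{ is heavy}\}}\int_U(|G|^q+|W|^q)$ is bounded uniformly in $\ep$.
\end{lem}
\begin{proof}
We work on the event that $U$ is heavy and omit the argument $z$. The sequence $(X_k)$ is a Gaussian random walk with drift $-Q\log2$, and its law does not depend on $z$. For $t\in\mathbb Z$, put $I_{k,t}=\one\{X_k\in[t,t+1)\}$ and $N_t=\sum_kI_{k,t}$. Each moment of $N_t$ is bounded uniformly in $t$ and $\ep$. So, if $V_k(z)\ge0$ is independent of $X_k(z)$, then
\begin{equation}\label{eq:green}
\E\int_U\sum_kI_{k,t}V_k\preceq\sup_k\E\int_UV_k .
\end{equation}

Let $O_k(z)$ be $1+Q$ plus the largest absolute difference between $h_{8\cdot2^{-k}}(z)$ and any of the numbers $h_{|S|/2}(v_S)$ and $\bar h(S)$. Here $S$ ranges over the dyadic squares in $B_{8\cdot2^{-k}}(z)$ of level $k-1$, $k$ or $k+1$. Then $O_k$ is independent of $X_k$ and has a uniform Gaussian tail.

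\medskip\noindent\emph{Step 1: the function $G$.} Let $k$ be the first level at which $R_k(z)$ is not heavy, so that $|X_k|\le O_k$. Suppose the tile of $z$ has level $k+i$. If $i\ge1$, then the parent of this tile meets a heavy square, so it meets $\partial R_k(z)$. Hence
\[
i\le i_k(z):=2+\log_2\big(2^{-k}/\dist(z,\partial R_k(z))\big).
\]
It follows that
\[
|G|\le V_k:=C+O_k+\max_{0\le i\le i_k}\big(|X_{k+i}-X_k|+O_{k+i}\big).
\]
The variable $V_k$ is independent of $X_k$, and each of its moments under $dz\,d\PP$ is bounded uniformly in $k$. Since $|G|^q\le\sum_k\one\{|X_k|\le V_k\}V_k^q$, the bound for $G$ follows by summing \eqref{eq:green} over $t$.

\medskip\noindent\emph{Step 2: distortion is small unless $X_k$ is of order one.} We claim that
\begin{equation}\label{eq:e}
\E\int_U\sum_kI_{k,t}\one\{R_k\text{ is split}\}\,e(R_k)\preceq e^{-c\sqrt{|t|}} .
\end{equation}
A split square has $X_k\ge-O_k$. Together with \eqref{eq:green}, this gives the claim for $t\le C$. Now let $t$ be large. Put $j=\lfloor c_1\sqrt t\rfloor$ with $c_1$ small, and let $k'=(k-j)\vee0$ and $P=R_{k'}(z)$.

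We may discard the terms with $|X_k-X_{k'}|>t/2$. Indeed, condition on this increment and use the bound on $\E N_t$; their total is $\preceq e^{-ct^2/j}$. By \eqref{eq:green}, we may also discard the terms with $k'>0$ and $\dist(z,\partial P)\le2^{-j/2}|P|$, at a cost of $O(2^{-j/2})$. In each remaining term, $R_k$ meets a heavy square inside $P$. So $P$ is heavy, and $X_{k'}\in[t/2,2t]$.

Put $\delta_P=\sup|\Psi^P-\id|/|P|$. We have
\[
e(R_k)\preceq2^{-j/2}+2^j(\delta_P\wedge1).
\]
To see this, we may assume that $2^j\delta_P$ is small. Then $\Psi^P$ changes the area of each child of $R_k$ by a factor $1+O(2^j\delta_P)$. On $P$ we have $\Psi=g\circ\Psi^P$ with $g$ conformal, and $g=\id$ if $k'=0$. By the Koebe distortion theorem, $|g'|$ varies by a factor $1+O(2^{-j/2})$ on $\Psi^P(R_k)$.

Let $m=\lfloor c_2t\rfloor$ with $c_2$ small, and condition on $X_{k'}\ge t/2$. By a union bound, all descendants $S$ of $P$ within $m$ generations have $M(S)>\ep$, except with probability $O(e^{-ct})$. If they do and $P$ is heavy, then they are all heavy and Lemma~\ref{lem:rate} applies to $\Psi^P$. The expected number of $k$ with $X_{k'}\in[t/2,2t]$ is $O(t)$. So the remaining terms contribute $\preceq t(2^{-j/2}+2^je^{-c\sqrt t})$, with $c$ independent of $c_1$. Taking $c_1$ small proves \eqref{eq:e}.

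\medskip\noindent\emph{Step 3: the function $W$.} Since $\bar h(R)$ is the mean of the four numbers $\bar h(R')$, we have $|b(R_k)|\preceq e(R_k)O_k$. Let $Z_t$ be the sum over $k$ in \eqref{eq:e}. Then
\[
|W|\preceq\sum_tZ_t\max_kI_{k,t}O_k .
\]
All moments of the maximum are bounded, by \eqref{eq:green}. Since $Z_t\le N_t$, interpolation with \eqref{eq:e} shows that each $L^q(dz\,d\PP)$ norm of $Z_t$ is summable in $t$. H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of assertion 1 of Theorem~\ref{thm:main}]
Let $\Theta=J(W+G-\frac Q2\log J)$. By Lemma~\ref{lem:GW} and the $L^{p/2}$ bound for $J$, the norm of $\Theta$ in $L^{p_1}(U)$ is tight for some $p_1>1$.

The variables $Y^\ep(R)=\int_R\Theta$ are local. Indeed, on $3R$ we have $\Psi=g\circ\Psi^{3R}$ with $g$ conformal, and $g\to\id$. So replacing $\Psi$ by $\Psi^{3R}$ multiplies $J$ by $1+o(1)$, uniformly on $R$. It changes $b(R_k(z))$, for $R_k(z)\subset R$, by at most $o(1)2^{-ck}O_k(z)$, since $\Psi^{3R}$ is H\"older continuous. The finitely many terms of $W$ from ancestors of $R$ tend to $0$, since $\Psi\to\id$. What remains is determined by $h|_{5R}$ and the triangulation in $3R$.

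Lemma~\ref{lem:01} now shows that every subsequential limit in law of $\Theta$, for the weak topology of $L^{p_1}(U)$, is a constant function.

Let $f$ be a $C^1$ function with compact support in the interior of $U$ and $\int f=0$. Fix $k_0$, and take $\ep$ so small that all squares of level at most $k_0$ are split. Put $\bar h_k(z)=\bar h(R_k(z))$. Then
\[
\hat h=\bar h_{k_0}+\sum_{k\ge k_0}\one\{R_k\text{ is split}\}(\bar h_{k+1}-\bar h_k).
\]
By the definition of $b$, we have $\int_RJ(\bar h_{k+1}-\bar h_k-b(R))=0$ for each $R$ of level $k$. The oscillation of $f\circ\Psi$ on $R$ is $\preceq\|\nabla f\|_\infty2^{-ck}$. So \eqref{eq:sigma} gives
\[
\int Q\tilde\sigma f=\int(f\circ\Psi)J\,\bar h_{k_0}+\int(f\circ\Psi)\,\Theta+o(1)+O\Big(\|\nabla f\|_\infty\sum_{k\ge k_0}2^{-ck}\int_UJO_k\Big).
\]
Here $o(1)$ accounts for the terms of $W$ of level less than $k_0$. As $\ep\to0$, the first integral tends to $\int f\bar h_{k_0}$ and the second tends to $0$. The last sum has mean $\preceq2^{-ck_0}$. Sending $k_0\to\infty$ gives $\int Q\tilde\sigma f\to(h,f)$.

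The same estimates apply to random mean-zero functions $f^\ep\to f$ in $C^1$ with supports in a fixed compact set. Finally, $\sigma^\ep\circ g^\ep=\tilde\sigma-\log|(g^\ep)'|$. Given a test function $f$ on $\D$, we take $f^\ep=|(g^\ep)'|^2f\circ g^\ep$ and conclude by \eqref{eq:F}.
\end{proof}

\subsection{Convergence of harmonic functions}\label{sec:harm}

We now restore the boundary clause. Identify a function on the vertices with its linear interpolation on $U\setminus E^\ep$. For a union $D$ of faces, let $\mathcal E^\ep(u,D)$ be the sum over these faces of half the squared increments of $u$ along their sides. On each face this is comparable to $\int|\nabla u|^2$. So removability has the following consequence:
\begin{equation}\label{eq:H1}
\text{every bounded function of finite energy on $\T^\ep$ belongs to $H^1(U)$.}
\end{equation}
For a continuous function $u$, let $Iu$ be the interpolation of its values at the vertices.

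\begin{prop}\label{prop:harm}
Let $g$ be continuous on $U$ and harmonic in its interior. Let $u^\ep$ be the minimizing extension of the values of $g$ on the boundary vertices. Then $\sup|u^\ep-g|\to0$ in probability.
\end{prop}
\begin{proof}
Truncation decreases energy. So $u^\ep$ satisfies the maximum principle on every set of non-boundary vertices, finite or not. Since harmonic polynomials are dense in $C(\partial U)$, we may assume that $g$ is one. Comparison with $Ig$ and \eqref{eq:H1} show that $u^\ep$ is bounded in $H^1(U)$.

\medskip\noindent\emph{Step 1: the effective conductivity.} For an interior square $R$ and $\xi\in\mathbb R^2$, let $m^\ep(R,\xi)$ be the minimum of $\mathcal E^\ep(u,R)$ over piecewise linear $u$ with $u-\xi\cdot z\in H^1_0(R)$. For small $\ep$ this is a quadratic form in $\xi$, comparable to $|\xi|^2|R|^2$. It is local, and it is at most the sum of its values on the four children of $R$.

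Pass to a subsequence along which $(h,m^\ep)$ converges in law to $(h,m)$. As a function of $z$, the sequence $4^km(R_k(z),\xi)$ is a bounded dyadic submartingale, so it converges a.e. By Lemma~\ref{lem:01} the limit is a deterministic quadratic form. By the symmetry under quarter turns, it equals $a|\xi|^2$ for some $a>0$. Using the Skorokhod representation, we may assume that $m^\ep\to m$ and that the mesh tends to $0$ almost surely.

\medskip\noindent\emph{Step 2: lower bound.} Suppose that $u^\ep\to u$ weakly in $H^1$ along a further subsequence. Fix $k$ and $N$. For an interior square $R$ of level $k$, let $\ell_R$ be the affine function with the same mean and the same mean gradient $\xi_R$ as $u$ on $R$.

Take $N$ cutoff functions which vanish near $\partial R$, equal $1$ at distance $|R|/N$ from $\partial R$, and have separated transition layers and gradients $\preceq N^2/|R|$. For one of them, say $\chi$, the faces meeting its layer carry at most a fraction $1/N$ of the energy of $u^\ep$ in $R$. Using $\ell_R+I(\chi(u^\ep-\ell_R))$ as a competitor gives
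\[
m^\ep(R,\xi_R)\le\Big(1+\frac CN\Big)\mathcal E^\ep(u^\ep,R)+\frac CN|\xi_R|^2|R|^2+\frac{CN^4}{|R|^2}\int_R|u^\ep-\ell_R|^2 .
\]
By the Poincar\'e inequality, the limit of the last term is at most $CN^4\int_R|\nabla u-\xi_R|^2$. Sum over $R$, and send $\ep\to0$, then $k\to\infty$, then $N\to\infty$. We obtain
\[
\liminf_{\ep\to0}\mathcal E^\ep(u^\ep,U)\ge a\int_U|\nabla u|^2 .
\]

\medskip\noindent\emph{Step 3: upper bound.} For each interior $R$ of level $k$, let $w_R$ be the minimizer for $m^\ep(R,\nabla g(v_R))$. The function
\[
Ig+\sum_R\big(w_R-\nabla g(v_R)\cdot z\big)\one_R
\]
has the same boundary values as $u^\ep$. For small $\ep$, its energy is at most $\sum_Rm^\ep(R,\nabla g(v_R))+O(2^{-k})$. Hence $\limsup\mathcal E^\ep(u^\ep,U)\le a\int|\nabla g|^2$. Since $u-g\in H_0^1(U)$, Step 2 forces $u=g$.

\medskip\noindent\emph{Step 4: uniform convergence.} Fix $x\in U$ and a small $\delta$ which exceeds twice the mesh. Let $\Gamma_r=\{z\in U:\|z-x\|_\infty=r\}$, which is connected for small $r$. Let $s(r)$ be the sum of the oscillations of $u^\ep$ on the faces meeting $\Gamma_r$. A face $T$ meets $\Gamma_r$ for an interval of $r$ of length at most $\diam T$, and the oscillation on $T$ is $\preceq\|\nabla u^\ep\|_{L^2(T)}$. By Cauchy--Schwarz,
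\[
\int_\delta^{\sqrt\delta}s(r)\frac{dr}r\preceq\sqrt{\log(1/\delta)}\,\|\nabla u^\ep\|_2 .
\]
For a.e.\ $r$, the set $\Gamma_r\cap E^\ep$ has zero length, and by \eqref{eq:H1} the function $u^\ep$ is absolutely continuous on $\Gamma_r$. So for some $r\in(\delta,\sqrt\delta)$, the oscillation of $u^\ep$ over the union of the faces meeting $\Gamma_r$ is $O((\log1/\delta)^{-1/2})$. By the maximum principle and the smoothness of $g$, the same bound holds inside $\Gamma_r$. This upgrades $L^2$ convergence to uniform convergence.
\end{proof}

\subsection{Convergence of the Tutte embedding and the walk}

\begin{proof}[Proof of assertions 2 and 3 of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:harm}, the discrete harmonic measure from $o$ converges weakly to the harmonic measure of $U$ from $o$, which has no atoms. So the boundary values of $\Phi^\ep$ converge uniformly to those of $\varphi$. The proposition and the maximum principle give $\Phi^\ep\to\varphi$ uniformly. Together with \eqref{eq:F}, this is assertion 2.

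By assertion 2 and conformal invariance, it suffices to prove that the walk, drawn in $U$, converges to Brownian motion stopped at $\partial U$. Let $(Z_j)$ be the stopped walk on $A_n$. It can jump only along an edge or across a component of the complement of $A_n$. Since $E^\ep$ is totally disconnected, the diameters of these components tend to $0$ uniformly as $n\to\infty$. So for large $n$, all jumps are at most three times the mesh.

Let $u$ and $w$ be the minimizing extensions of the boundary values of $z$ and $z^2$. Conditionally on $\T^\ep$, both $M_j=u(Z_j)$ and $w(Z_j)$ are bounded complex martingales. Put $Y_j=M_j^2-w(Z_j)$. By Proposition~\ref{prop:harm}, there is a random $\eta$, tending to $0$ in probability, which bounds $|M_j-Z_j|$, $|Y_j|$ and $|\Delta M_j|$. It does not depend on the starting point or on large $n$.

With $(\mathcal F_j)$ the filtration of the walk, define
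\[
V_j=\sum_{i\le j}\E[|\Delta M_i|^2\mid\mathcal F_{i-1}],\qquad C_j=\sum_{i\le j}\E[(\Delta M_i)^2\mid\mathcal F_{i-1}] .
\]
Then $\E V_\infty\preceq1$, the process $Y-C$ is a martingale, and $|\Delta C_j|\le\Delta V_j$. Expanding $\E|Y_j|^2$ gives
\[
\sum_j\E|\Delta Y_j|^2\le\eta^2+2\eta\,\E V_\infty .
\]
By Doob's inequality, $\E\sup_j|C_j|^2\preceq\eta$. So the covariance of $M$ is asymptotically scalar.

By the martingale invariance principle, $M$ parameterized by $V/2$, and continued by an independent Brownian motion after it stops, converges to planar Brownian motion. The process $M$ stays in $U$ and stops on $\partial U$. Brownian motion leaves $U$ immediately upon hitting $\partial U$, so the stopped curves converge as well. The argument applies along any convergent sequence of starting points, which gives the uniformity.
\end{proof}

\section{Removability of the thick points}\label{sec:rem}

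In this section we prove Theorem~\ref{thm:rem}. Write $h^k=h_{2^{-k}}$. A \emph{metric} is a continuous function $\rho\ge0$, and $\ell_\rho(\gamma)=\int_\gamma\rho\,ds$. The \emph{fill} of a compact set is its union with its bounded complementary components. A \emph{circuit around} a set $A$ is a compact connected set of finite length whose fill contains $A$.

\begin{prop}\label{prop:key}
Fix $\eta>0$. With probability tending to $1$ as $n\to\infty$, the following holds. For each dyadic square $S\subset U$ of level $k\le n$ and each metric $\rho$, there is a circuit $\gamma\subset5S$ around $S$ such that
\[
|h^n-h^k(v_S)|\le\eta n\ \text{ on }\gamma,\qquad\ell_\rho(\gamma)\le e^{\eta n}\|\rho\|_{L^2(5S)} .
\]
\end{prop}

It is essential that $\rho$ may depend on $h$.

We glue circuits as follows. Let $B\neq B'$ be touching dyadic squares of equal size, and take circuits around them in the interiors of $3B$ and $3B'$. Their fills meet, and neither fill can contain both squares. So the two circuits intersect.

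By Gaussian concentration and a union bound, with probability tending to $1$ we have, for all $z,z'\in[-10,10]^2$ and $k,k'\le n$,
\begin{equation}\label{eq:reg}
\begin{gathered}
|h^k(z)|\le C\sqrt{(k+1)n},\\
|h^k(z)-h^{k'}(z')|\le n^{2/3}\quad\text{if }k\le k'\le k+3\log_2n\text{ and }|z-z'|\le10\cdot2^{-k}.
\end{gathered}
\end{equation}

\subsection{Circuits for exponential conductivities}

For a positive continuous function $\sigma$ on a region $D$ and a family $\Gamma$ of curves or circuits in $D$, put
\[
\Lambda(\Gamma,\sigma)=\sup_\rho\frac{\inf_{\gamma\in\Gamma}\ell_\rho(\gamma)}{(\int_D\sigma\rho^2)^{1/2}} .
\]
Its square is the extremal length, or resistance, of $\Gamma$ for the conductivity $\sigma$. For a dyadic square $B$ of level $k$, let $\Lambda_B(\beta,m)$ be this quantity for the circuits around $B$ in the interior of $3B$, with $\sigma=\exp(\beta(h^{k+m}-h^k(v_B)))$.

\begin{lem}\label{lem:dual}
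For each $K>0$ there is $C$ such that $\E\log^+\Lambda_B(\beta,m)\le C\sqrt{m+1}$ for all $m\ge0$ and $|\beta|\le K$.
\end{lem}
\begin{proof}
By scaling we may take $|B|=1$, and we may assume that $m$ is large.

\medskip\noindent\emph{Step 1: crossing a square.} Let $\Gamma$ and $\Gamma'$ be the families of horizontal and vertical crossings of $B$. For any metrics $\rho$ and $\rho'$, Besicovitch's inequality gives
\[
\inf_\Gamma\ell_\rho\cdot\inf_{\Gamma'}\ell_{\rho'}\le\int_B\rho\rho' .
\]
(Map a point to its $\rho$-distance from the left side and its $\rho'$-distance from the bottom. The image covers a rectangle whose sides are the two infima, and the Jacobian is at most $\rho\rho'$.) By Cauchy--Schwarz, $\Lambda(\Gamma,\sigma)\Lambda(\Gamma',1/\sigma)\le1$. The two factors have the same law, so $\PP[\Lambda(\Gamma,\sigma)\le1]\ge1/2$.

\medskip\noindent\emph{Step 2: crossing a long rectangle.} Fix an integer $N\ge e^{7\pi}$, and cut the left and right sides of $B$ into $N$ equal intervals. The quantity $\Lambda^{-2}$ is subadditive in the curve family. So for some pair of intervals, the family $\Gamma_0$ of crossings between them satisfies
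\[
\PP[\Lambda(\Gamma_0,\sigma)\le N]\ge1/(2N^2).
\]
Let $x$ and $y$ be the midpoints of the left and right intervals, and set $\psi(z)=\log(z-x)-\log(y-z)$. This map is conformal in a neighborhood of the compact set $D=\{z\in B:|\operatorname{Re}\psi(z)|\le7\pi\}$. It sends $D$ into the rectangle $P=[-7\pi,7\pi]\times[-\pi,\pi]$. Every curve in $\Gamma_0$ has a subarc in $D$ whose image crosses $P$ the long way.

Extremal length is conformally invariant. Near $\psi(D)$, the law of $\tilde h=h\circ\psi^{-1}$ is equivalent to that of $h$. The differences $\tilde h^m(\psi(z))-h^m(z)$ have bounded variance, and their supremum over $D$ has mean $O(\sqrt m)$. There are only finitely many choices of $\psi$. It follows that with probability at least $c$, the long crossings of $P$ have $\log\Lambda\le C\sqrt m$ for the conductivity $\sigma$. The same is true for any fixed rectangle similar to $P$, by composing $\psi$ with a similarity.

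\medskip\noindent\emph{Step 3: concentration.} By \eqref{eq:CM}, the variable $\log\Lambda$ for such a rectangle is a Lipschitz function of the field with constant $O(\sqrt m)$. Together with Step 2, this gives $\E\log^+\Lambda\preceq\sqrt m$. Long crossings of four suitable rectangles in the interior of $3B$ form a circuit around $B$, and their lengths add.
\end{proof}

The next lemma holds in all squares at once. It also keeps the circuit away from unusually large increments of the field.

\begin{lem}\label{lem:unif}
There is a universal $C_0$ such that for each $K>0$, the following holds with probability tending to $1$ as $n\to\infty$. Let $k\le l\le n$ and $|\beta|\le K$, and let $B$ be a dyadic square of level $k$ meeting $5U$. Put
\[
Y=h^l-h^k(v_B),\qquad D_B=\{z\in3B:|Y(z)|\le C_0(l-k)+n^{3/4}\}.
\]
Then for each metric $\rho$ there is a circuit $\gamma$ around $B$, in the interior of $3B$, with
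\[
\ell_\rho(\gamma)^2\le e^{n^{3/4}}\int_{D_B}e^{\beta Y}\rho^2 .
\]
\end{lem}
\begin{proof}
Let $j=k+\lceil2\log_2n\rceil$. If $l\le j$, then $|Y|\le n^{2/3}$ on $3B$ by \eqref{eq:reg}, and the boundary of one of the concentric squares will do. Assume that $l>j$. Since $|Y|\preceq n$, it suffices to treat $\beta\in n^{-1}\mathbb Z$.

For a square $B'$ of level $j$, put
\[
Z_{B'}=\log^+\Lambda_{B'}(\beta,l-j)+\Big(\sup_{3B'}|h^l-h^j(v_{B'})|-C_0(l-j)\Big)^+ .
\]
If $C_0$ is large, then $\E Z_{B'}\preceq\sqrt n$, by Lemma~\ref{lem:dual} and the usual bound for the maximum of the field. Call $B'$ \emph{bad} if $Z_{B'}>n^{2/3}$.

Consider $n$ distinct squares of level $j$. The squares $6B'$ have bounded overlap. By \eqref{eq:CM} and Cauchy--Schwarz, the sum of their variables $Z_{B'}$ is therefore Lipschitz with constant $O(n)$. Its mean is $O(n^{3/2})$, and it exceeds $n^{5/3}$ if all the squares are bad. So they are all bad with probability at most $e^{-cn^{4/3}}$.

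There are $e^{O(n)}$ choices of $j$, $l$, $\beta$ and a path of $n$ touching squares in $[-10,10]^2$. Hence, with probability tending to $1$, no such path is entirely bad.

The annulus $2B\setminus B$ is at least $n^2/2$ squares wide. So it contains a closed chain of $O(n^4)$ squares which surrounds $B$ and has no bad square. Glue nearly shortest circuits around the squares $B'$ of this chain. By \eqref{eq:reg}, we have $|h^j(v_{B'})-h^k(v_B)|\le n^{2/3}$. Thus $3B'\subset D_B$, and the required inequality holds with the constant $e^{O(n^{2/3})}$.
\end{proof}

\subsection{From exponential to Gaussian conductivities}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may assume that $\eta<1/2$. Let $A=16/\eta^2$, and let $\theta>0$ be a small constant to be chosen. We work on the events of \eqref{eq:reg} and Lemma~\ref{lem:unif}, with $K$ a large multiple of $A$.

Put $l_i=(k+i\lceil\theta n\rceil)\wedge n$, and let $I\le1+1/\theta$ be the first $i\ge1$ with $l_i=n$. Define
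\[
H_i=h^{l_i}-h^k(v_S),\qquad\sigma_i=\exp(-AH_i^2/n).
\]
Let $S_1=3S$, and for $1\le i<I$ let $S_{i+1}$ be the $\ell^\infty$ neighborhood of $S_i$ of radius $2\cdot2^{-l_i}$. For large $n$, we have $S_I\subset5S$. Let $\Lambda_i$ be the value of $\Lambda$ for the circuits around $S$ in $S_i$, with conductivity $\sigma_i$. We claim that
\begin{equation}\label{eq:step}
\Lambda_1\le e^{CA\theta^2n+o(n)},\qquad\Lambda_{i+1}\le e^{CA\theta^2n+o(n)}\Lambda_i ,
\end{equation}
where $C$ is universal and $o(n)$ is uniform in $S$.

Fix $\rho$ and a square $B$ of level $l_i$, where $B=S$ if $i=0$ and $B$ meets $S_i$ otherwise. Put $\beta=-2AH_i(v_B)/n$, so that $|\beta|\le K$, and let $Y=h^{l_{i+1}}-h^{l_i}(v_B)$. Then
\[
\sigma_{i+1}=\sigma_i(v_B)\,e^{\beta Y}e^{-AY^2/n}.
\]
On $D_B$ we have $Y^2/n\le C\theta^2n$. So Lemma~\ref{lem:unif} gives a circuit $\gamma_B$ around $B$ whose $\rho$-length $a_B$ satisfies
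\begin{equation}\label{eq:aB}
\sigma_i(v_B)\,a_B^2\le e^{CA\theta^2n+o(n)}\int_{3B}\sigma_{i+1}\rho^2 .
\end{equation}
For $i=0$, this is the first part of \eqref{eq:step}.

For $i\ge1$, choose continuous $\chi_B$ with $\one_{3B}\le\chi_B\le\one_{4B}$, and define the coarse metric
\[
\tilde\rho=\sum_Ba_B|B|^{-1}\chi_B .
\]
By \eqref{eq:reg}, we have $\sigma_i\le e^{o(n)}\sigma_i(v_B)$ on $4B$. Together with \eqref{eq:aB} and bounded overlap, this gives
\[
\int_{S_i}\sigma_i\tilde\rho^2\le e^{CA\theta^2n+o(n)}\int_{S_{i+1}}\sigma_{i+1}\rho^2 .
\]
Let $\tilde\gamma\subset S_i$ be a circuit around $S$. If it meets $B$, then it has length at least $|B|$ in $3B$. Hence
\[
\sum_{B:\,B\cap\tilde\gamma\ne\emptyset}a_B\le\ell_{\tilde\rho}(\tilde\gamma).
\]
The union of the corresponding circuits $\gamma_B$ is connected and its fill contains $\tilde\gamma$. So it is a circuit around $S$ in $S_{i+1}$. This proves \eqref{eq:step}.

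Each block of scales costs order $\theta^2n$ in the exponent, and there are only about $1/\theta$ blocks. Thus $\Lambda_I\le e^{CA\theta n+o(n)}\le e^{\eta n/2}$, once $\theta$ is small.

It remains to keep the circuit off the set $F=\{z\in5S:|H_I(z)|\ge\eta n\}$. We may assume that $\|\rho\|_{L^2(5S)}=1$. By \eqref{eq:reg}, there is a continuous $\chi:5S\to[0,1]$ which equals $1$ within distance $2^{-n}$ of $F$ and vanishes where $|H_I|\le\eta n/2$. The metric $\rho'=\rho+4^n\chi$ satisfies
\[
\int_{5S}\sigma_I(\rho')^2\le2+50\cdot16^ne^{-A\eta^2n/4}\le3 .
\]
So some circuit around $S$ has $\rho'$-length at most $e^{\eta n}$. A circuit around $S$ which meets $F$ has $\rho'$-length at least $2^{n-1}>e^{\eta n}$. Hence our circuit avoids $F$.
\end{proof}

\subsection{Detours around the thick points}

\begin{proof}[Proof of Theorem~\ref{thm:rem}]
The set in the theorem has zero area. Removability is a local property, so by translation invariance we may restrict attention to $U$. There the set is covered by the compact sets
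\[
T_{a,N}=\{z\in U:|h^k(z)|\ge ak\text{ for all }k\ge N\},\qquad a\in\mathbb Q_{>0},\ N\in\mathbb N .
\]

\medskip\noindent\emph{Step 1: a cover of small area.} Fix $a$. Let $\mathcal S_n$ be the collection of maximal dyadic squares $S\subset U$ whose level $k$ is at most $n$ and for which $|h^k(v_S)|\ge an/2$. On the event \eqref{eq:reg}, for large $n$:
\begin{itemize}
\item these squares cover $T_{a,N}$;
\item their levels are at least $c(a)n$;
\item by maximality, each satisfies $|h^k(v_S)|\le an/2+n^{2/3}$.
\end{itemize}
By the Gaussian tail bound and Markov's inequality, there is $b=b(a)>0$ such that $\sum_{S\in\mathcal S_n}|S|^2\le e^{-bn}$ with probability tending to $1$.

Take $\eta=\min(a/8,b/4)$. Almost surely, these events and that of Proposition~\ref{prop:key} all hold for infinitely many $n$. We consider only such $n$.

\medskip\noindent\emph{Step 2: subsets of $T_{a,N}$.} Let $E\subset T_{a,N}$ be compact, let $V$ be open and let $u\in H^1(V\setminus E)$. By density, we may assume that $u$ is smooth in $V\setminus E$. Set $\nabla u=0$ on $E$, and fix a rectangle $[x_1,x_2]\times[y_1,y_2]\subset V$.

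Keep only the squares of $\mathcal S_n$ which meet both $E$ and this rectangle. For large $n$, they satisfy $5S\subset V$. Let $\rho\le|\nabla u|$ be a metric on $V$ which vanishes near $E$ and equals $|\nabla u|$ where $|h^n|\le3an/4$. The circuit $\gamma_S$ given by Proposition~\ref{prop:key} lies in $\{|h^n|\le3an/4\}$. So it avoids $E$, and
\[
\int_{\gamma_S}|\nabla u|\,ds\le e^{\eta n}\|\nabla u\|_{L^2(5S)} .
\]

Let $L_y$ be the segment from $(x_1,y)$ to $(x_2,y)$, and suppose that its endpoints are not in $E$. For large $n$, they are outside the fills of all the circuits $\gamma_S$. Follow $L_y$ from left to right. Whenever it meets a connected component of $\bigcup_{S\cap L_y\ne\emptyset}\gamma_S$, continue within that component to its rightmost point on $L_y$. This path avoids $E$. Therefore
\[
|u(x_2,y)-u(x_1,y)|\le\int_{L_y}|\nabla u|\,ds+D_n(y),\qquad D_n(y):=\sum_{S\cap L_y\ne\emptyset}\int_{\gamma_S}|\nabla u|\,ds .
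\]
Each point lies in $O(n)$ of the squares $5S$. By Cauchy--Schwarz,
\[
\int D_n(y)\,dy\le e^{\eta n}\sum_S|S|\,\|\nabla u\|_{L^2(5S)}\preceq\sqrt n\,e^{\eta n-bn/2}\|\nabla u\|_{L^2(V)}\to0 .
\]
So for a.e.\ such $y$ the inequality holds without $D_n(y)$. The same is true for vertical segments. Thus the distributional derivatives of $u$ in $V$ are bounded by $|\nabla u|\in L^2$, and $u\in H^1(V)$.

\medskip\noindent\emph{Step 3: the general case.} Let $E\subset\bigcup_{a,N}T_{a,N}$ be compact and let $u\in H^1(V\setminus E)$. Let $E'\subset E\cap V$ be the set of points having no neighborhood in which $u$ is of class $H^1$. It is closed in $V$. Suppose that it is non-empty. By Baire's theorem, there is a closed ball in $V$, centered at a point of $E'$, in which $E'$ is contained in a single $T_{a,N}$. Step 2, applied to $E'$ in this ball, gives a contradiction.
\end{proof}

\section{Possible extensions}\label{sec:ext}

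\noindent\textbf{Loop-decorated maps.} It remains to prove the conjecture of \cite{GS25} for the maps of \cite{AG23}. Theorem~\ref{thm:rem} shows that thick points present no obstruction in the continuum, for any $\cc<25$. What is missing is an a priori embedding of those maps with good energy bounds.

\medskip\noindent\textbf{The ungraded subdivision.} If only the heavy squares are subdivided, a tile can have arbitrarily many neighbors, and points of $E^\ep$ can lie on its boundary. Our upper bounds for the energy then fail. We do not know whether harmonic functions on that graph have the same limit when $Q$ is small.

\medskip\noindent\textbf{Circle packing.} We expect that Theorem~\ref{thm:rem} also implies that $\T^\ep$ has a unique circle packing of the disk, up to M\"obius maps, and that this packing converges to $\varphi$.

\appendix
\section{Proof of the zero-one law}\label{sec:app}

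\begin{proof}[Proof of Lemma~\ref{lem:01}]
Let $G(z)$ be the limit in the statement, and let $f$ be bounded and continuous. For $R$ of level $k$, put $q_R=\E[f(4^kY(R))\mid h]$. The law of $h$ does not depend on $\ep$, so $q_R$ is the weak $L^2$ limit of $f(4^kY^\ep(R))$. By locality, $q_R$ is therefore a function of $h(v_R+\cdot)|_{5R-v_R}$. By translation invariance, it is the same function for all $R$ of level $k$.

Suppose that $R$ and $R'$ have level $k$, and that $5R$ and $5R'$ are disjoint. Under the product of the laws of $h|_{5R}$ and $h|_{5R'}$, weak limits of bounded functions of the two factors multiply. The joint law is absolutely continuous with respect to this product, so the same holds for it. Hence
\begin{equation}\label{eq:fact}
\E\big[f(4^kY(R))f(4^kY(R'))\big]=\E[q_Rq_{R'}].
\end{equation}

For a.e.\ $z$, almost surely $q_{R_k(z)}\to\E[f(G(z))\mid h]$. The limit is measurable with respect to the germ of $h$ at $z$, so it is a deterministic number $q(z)$. For each dyadic rational vector $t$, we have $R_k(z+t)=R_k(z)+t$ for large $k$. So $q(z+t)=q(z)$ for a.e.\ $z$ with $z,z+t\in U$. Hence $q$ is a.e.\ constant.

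By \eqref{eq:fact}, we have $\E[f(G(z))f(G(w))]=q^2$ for a.e.\ $(z,w)$. So $\int_Rf(G)$ has variance zero and equals $q|R|^2$ for every dyadic square $R\subset U$. Thus almost surely $f(G)=q$ a.e. We conclude by letting $f$ range over a countable family which separates points.
\end{proof}

\end{document}
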